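\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\ff}{\mathsf f}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The localization length of the 2D directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
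The endpoint of the directed polymer on $\Z^2$ localizes at every inverse temperature $\beta>0$, but the known proofs do not give the size of the region that holds it. We determine this size for Gaussian disorder and small $\beta$, for polymers of arbitrarily large length. At most times, all but a small fraction of the endpoint law lies in a bounded number of balls of radius $e^{\pi/(2\beta^2)}$, while much smaller balls carry negligible mass. Inside these balls the law is intermittent. It is carried by $\beta^{1+o(1)}e^{\pi/\beta^2}$ sites, and we identify the Gaussian correction to this count. The proof builds on the method of Ganguly and Nam for the critical stochastic heat flow, in which a partition function is factored into blocks across scales and examined on the rare event that carries its mass. In our setting this shows that one correlation time regularizes every initial distribution, uniformly in $\beta$.
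\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

Let $S$ be the simple random walk on $\Z^2$, with law $P$ and transition probabilities $q_n$. Let $(\omega(j,x))$ be independent standard Gaussian variables, with law $\P$. For $\beta>0$ put
\[
\eta(j,x):=e^{\beta\omega(j,x)-\beta^2/2}-1,\qquad \sigma^2:=\Var\eta(j,x)=e^{\beta^2}-1 .
\]
The point-to-point partition functions of the directed polymer are
\[
Z_{a,b}(x,y):=E\Big[\prod_{j=a+1}^{b}\big(1+\eta(j,S_j)\big)\one_{\{S_b=y\}}\,\Big|\,S_a=x\Big].
\]
The partition function, the endpoint law and the free energy are
\[
Z_n:=\sum_yZ_{0,n}(0,y),\qquad \mu_n(y):=\frac{Z_{0,n}(0,y)}{Z_n},\qquad \ff:=\lim_{n\to\infty}\frac{\E\log Z_n}{n}.
\]
By superadditivity the last limit is also a supremum; see \cite{Comets} for background.

\medskip\noindent\textbf{Localization.}
Carmona and Hu \cite{CH} and Comets, Shiga and Yoshida \cite{CSY} showed that $\ff<0$ forces $\mu_n$ to have atoms whose size does not vanish on average over $n$. Vargas \cite{Vargas} introduced the stronger property that such atoms carry all of the mass. Bates and Chatterjee \cite{BC} proved that this property is equivalent to $\ff<0$, and that with positive frequency almost all of the mass lies in a set of bounded diameter. Lacoin \cite{Lacoin} proved that $\ff<0$ for every $\beta>0$ in two dimensions, so these results apply at all temperatures. The argument of \cite{BC} is by compactness at fixed $\beta$ and gives no bound on the number of atoms or on the size of the region. Detailed descriptions of the endpoint law are available for solvable models in one dimension \cite{CN,DZ}.

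\medskip\noindent\textbf{High temperature.}
Following \cite{Lacoin,BL}, Berger, Caravenna and Turchi \cite{BCT} and Berger and Nakajima \cite{BN} established that $-\ff\asymp e^{-\pi/\sigma^2}$. Accordingly, $e^{\pi/\sigma^2}$ is interpreted as a correlation time \cite[Remark 1.2]{BN}. Over a \emph{bounded} number of correlation times, the rescaled partition functions converge as $\beta\to0$ to the critical 2D stochastic heat flow (SHF) \cite{CSZ}, whose local structure is now well understood. Gu and Tsai \cite{GT} found that its small ball averages are asymptotically log-normal. Ganguly and Nam \cite{GN} showed that its mass is carried by $\varepsilon^{-2}(\log\varepsilon^{-1})^{-1/2+o(1)}$ balls of radius $\varepsilon$. Moments of real order were estimated in \cite{BTZ,LX}, and the renormalized logarithm was constructed in \cite{KPZ}.

Localization, however, takes place over an unbounded number of correlation times, where convergence to the SHF gives no information. Our goal is the following.

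\begin{center}
\textit{Describe the localized endpoint law, with the correct dependence on $\beta$.}
\end{center}

\noindent This involves two questions which, to our knowledge, have remained open.

\smallskip\noindent $(1)$ How wide are the regions in which the endpoint localizes?

\smallskip\noindent $(2)$ How many sites carry its law, and how heavy are they?

\subsection{Main results}
Let $R_n:=\sum_{a=1}^nq_{2a}(0)=\frac1\pi\log n+O(1)$, and define the correlation time by
\begin{equation}\label{defN}
N=N_\beta:=\max\{n:R_n\le\sigma^{-2}-1\},\qquad\text{so that}\qquad N\asymp e^{\pi/\beta^2}.
\end{equation}
We write $\BB(x,r)$ for the set of lattice points within Euclidean distance $r$ of $x$. The first theorem identifies $\sqrt N\asymp e^{\pi/(2\beta^2)}$ as the localization length.

\begin{theorem}\label{main1}
There are constants $\beta_0,c,C>0$ such that the following holds for all $\beta\in(0,\beta_0]$.
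\begin{enumerate}
\item[\rm(i)] For all $n\ge1$ and $\delta\in(0,1/2)$,
\begin{equation}\label{loc}
\frac1n\sum_{k=1}^n\E\,\mu_k\Big(\big\{x:\mu_k(\BB(x,\sqrt N))<\delta\big\}\Big)
\le\frac{C}{(\log\delta^{-1})^{1/3}}+\frac{CN}{n}\log\frac1{\beta\delta}.
\end{equation}
\item[\rm(ii)] For every time $k\ge2N$ and all $r\in[N^{-1/2},1]$,
\[
\E\max_x\mu_k\big(\BB(x,r\sqrt N)\big)\le Cr^c .
\]
\end{enumerate}
\end{theorem}

The second theorem describes the law inside the localization regions. Let $\Phi$ be the standard Gaussian distribution function, and set
\[
\lambda:=\log\beta^{-1},\qquad \cN_k(t):=\min\{\#A:\ A\subset\Z^2,\ \mu_k(A)\ge t\}.
\]

\begin{theorem}\label{main2}
Let $\beta\to0$, and let $n=n(\beta)$ satisfy $n/(N\lambda)\to\infty$. Let $k$ be uniform on $\{1,\dots,n\}$ and independent of $\omega$. The following hold in probability.
\begin{enumerate}
\item[\rm(i)] For every $y\in\R$,
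\[
\mu_k\Big(\Big\{x:\mu_k(x)\le\frac{e^{y\sqrt{2\lambda}}}{\beta N}\Big\}\Big)\longrightarrow\Phi(y).
\]
\item[\rm(ii)] For every $t\in(0,1)$,
\[
\log\cN_k(t)=\frac\pi{\beta^2}-\log\frac1\beta+\big(\Phi^{-1}(t)+o(1)\big)\sqrt{2\log\frac1\beta}\,.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The points $x$ with $\mu_k(\BB(x,\sqrt N))\ge\delta$ can be covered by $1/\delta$ balls of radius $2\sqrt N$. Thus \eqref{loc} places most of the mass in a number of balls that depends on neither $\beta$ nor $n$. Part (ii) shows that no smaller order of radius would do. Since there is no upper restriction on $n$, both theorems cover the limit $n\to\infty$ followed by $\beta\to0$.
\end{remark}

\begin{remark}
The localization regions contain about $N$ sites, but only $\beta^{1+o(1)}N$ of them carry the mass. The relation between free energy and overlap \cite{CH,CSY} puts $\sum_x\mu_k(x)^2$ at order $\beta^{-2}/N$ on average, which would suggest $\beta^2N$ sites. This guess fails because the overlap is dominated by atypically heavy sites. Since $\beta\asymp(\log N)^{-1/2}$, the true exponent is the one found for the SHF in \cite{GN}.
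\end{remark}

\begin{remark}
We treat Gaussian disorder only, because we rely on a convexity inequality from \cite{LX}. As in \cite{CH,CSY,BC}, the localization statement \eqref{loc} is averaged over time. We do not show that a single ball suffices.
\end{remark}

\subsection{Idea of the proof}\label{idea}
At fixed $\beta$, Bates and Chatterjee \cite{BC} rule out a diffuse component of $\mu_k$ as follows. Over a long time $M$, the expected increment of $\log Z$ is at least $M\ff-o(M)$ from every starting distribution. On average it equals $M\ff$. A diffuse component averages out the disorder and makes the increment close to $0$. Hence diffuse components are rare.

To obtain the localization length we must run this argument with $M=TN$, where $T$ does not depend on $\beta$. Its first step then fails. The polymer started from a point has $\E\log Z_N\approx-\lambda$, which is unbounded, whereas $M\ff\asymp-T$. We therefore have to show that $\mu_k$ never resembles a point mass, however it was produced by the past.

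\medskip\noindent\textbf{Blocks and size-biasing.}
The analysis of \cite{GN} uses the factorization into independent blocks on separated time scales from \cite{CD,GT}. Its key observation is that the factorization survives conditioning on the rare event that carries the mass. We use this principle in the following form: weighting the environment by the partition function inflates the total mass, but not the roughness of the normalized endpoint law.

Roughness is measured by the logarithmic energy $\cE_N$ used by Berger and Nakajima, who showed that a bounded energy is propagated with high probability \cite[Proposition 2.3]{BN}. We need the energy to \emph{become} bounded. If $u$ is the unnormalized endpoint measure at time $N$, then $\E\cE_N(u)$ can be as large as $\log N$. We prove that nevertheless
\[
\E\Big[|u|\sqrt{\cE_N(u/|u|)}\Big]\le C,
\]
where $|u|$ is the total mass, for every initial distribution. To do so we cut $[0,N]$ into blocks whose lengths $m_j$ satisfy $\log(N/m_j)\asymp2^j$. Under size-biasing, the $j$-th block multiplies the square root of the rescaled energy by at most $C2^{-j/2}$ and adds a constant. The initial condition is therefore forgotten.

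\medskip\noindent\textbf{From regularity to localization.}
We next show that every regular distribution achieves the increment $TN\ff$ up to an error $O(\sqrt T\log T)$. This combines fractional moment coarse-graining \cite{CV,Lacoin} with the regularization estimate for the time-reversed polymer. The argument of \cite{BC} then becomes quantitative and gives Theorem~\ref{main1}.

\medskip\noindent\textbf{Mass concentration.}
During the last $\delta N$ steps the total mass hardly changes, while the mass of each site is multiplied by a nearly log-normal variable of mean one. As in \cite{GN}, the sites that matter are those where this variable takes its size-biased value, here $\beta^{-1+o(1)}$. We read off the size-biased law from moments of order close to one, following a remark of Liu and Xie \cite{LX}.

\section{Key intermediate statements}

\subsection{Inputs from the literature}
We use three recent results. The first is the upper bound on the free energy.

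\begin{theorem}[{\cite[Theorem 2.8]{BCT}, see also \cite[Theorem 1.1]{BN}}]\label{inputF}
There is $c>0$ such that $\ff\le-ce^{-\pi/\sigma^2}$ for all small $\beta$. In particular, after decreasing $c$, we have $\ff\le-c/N$.
\end{theorem}

The second is a consequence of Ehrhard's inequality. It applies to all our partition functions, since the logarithm of a positive combination of exponentials is convex.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{LX}}]\label{inputLX}
Let $\log W$ be a convex function of a finite-dimensional Gaussian vector, with $\E W=1$. Put
\[
\varphi_W(p):=\frac{\log\E W^p}{p(p-1)}\quad(p\ne0,1),\qquad \varphi_W(0):=-\E\log W .
\]
Then $\varphi_W$ is nondecreasing on $\R\setminus\{1\}$.
\end{theorem}

In particular, for $p\in(0,1)$,
\begin{equation}\label{convex}
\E\log W\ge-\tfrac12\log\E W^2,\qquad \E W^{-1}\le\E W^2,\qquad \E W^p\le e^{p(1-p)\E\log W}.
\end{equation}
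The third result is needed only for Theorem~\ref{main2}.

\begin{theorem}[{\cite[Section 1.2]{KPZ}}]\label{inputKPZ}
Fix $t>0$ and $\vartheta\in\R$. Suppose that $N\to\infty$ with $\sigma^2R_N=1+(\vartheta+o(1))/\log N$, and let $m=2\lceil tN/2\rceil$. Then
\[
\E\log\sum_yZ_{0,m}(y,0)=-\tfrac12\log\log N+O(1).
\]
\end{theorem}

The choice \eqref{defN} satisfies this hypothesis with $\vartheta=-\pi$, and $\frac12\log\log N=\lambda+O(1)$.

\subsection{Key notations}
From now on $\beta$ is small. The constants $c,C>0$ are universal and may vary between occurrences.

Let $r_a:=\|q_a\|_2^2=q_{2a}(0)$. We use the standard bounds (see \cite{LL})
\begin{equation}\label{rw}
r_a\le\frac1{\pi a},\qquad q_a(x)\le\frac Cae^{-c|x|^2/a},\qquad P(|S_a|_\infty\ge d)\le4e^{-d^2/(2a)},
\end{equation}
valid for $a\ge1$. By the local limit theorem, with $e_1=(1,0)$,
\begin{equation}\label{llt}
q_N(x)+q_N(x-e_1)\ge c/N\qquad\text{for }|x|_\infty\le\sqrt N .
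\end{equation}
Put $L_m:=\sigma^{-2}-R_m$. Then $L_m\ge1$ for $m\le N$, and $L_N\le5/4$.

A \emph{measure} is a finitely supported function $u:\Z^2\to[0,\infty)$. We write $|u|$ for its mass, $\tau_zu:=u(\cdot-z)$ for its translates, and $uZ_{a,b}(y):=\sum_xu(x)Z_{a,b}(x,y)$. Its \emph{energy} at time scale $m\ge0$ is
\[
\cE_m(u):=\sum_{a=1}^m\|u*q_a\|_2^2 .
\]
The map $u\mapsto\cE_m(u)^{1/2}$ is increasing, homogeneous and subadditive. The quantity $\|u*q_a\|_2^2$ is nonincreasing in $a$ and is at most $|u|^2r_a$. Hence, for $m\le m'$,
\begin{equation}\label{scale}
\cE_{m'}(u)\le\cE_m(u)+|u|^2(R_{m'}-R_m),\qquad m\,\cE_{m'}(u)\le m'\,\cE_m(u).
\end{equation}

Let $\ell:=\lceil\sqrt N/2\rceil$. We partition $\Z^2$ into boxes $B_i:=\ell i+\{0,\dots,\ell-1\}^2$, $i\in\Z^2$, each of diameter at most $\sqrt N$. For box indices, $|i|$ is the supremum norm. Define
\[
\cD(u):=\sum_i\cE_N(u\one_{B_i})^{1/2},\qquad \Delta_\delta(u):=\sum_{i:\,u(B_i)<\delta}u(B_i).
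\]
The first is a local version of the energy, and the second is the diffuse mass at level $\delta$. Finally, for a probability measure $\mu$, let
\[
\psi_M(\mu):=\E\log|\mu Z_{0,M}| .
\]
This functional is concave, translation invariant and nonpositive.

\subsection{Intermediate propositions}
The first proposition is the regularization estimate. Nothing is assumed about $\mu$.

\begin{proposition}[Regularization in one correlation time]\label{reg}
Let $\mu$ be a probability measure and let $u=\mu Z_{0,N}$.
\begin{enumerate}
\item[\rm(a)] For $0\le k\le N$ we have $\E\,\cE_k(u)^{1/2}\le C(k/N)^{1/4}$. Moreover $\E\,\cD(u)\le C$.
\item[\rm(b)] For $t\ge1$ we have $\P\big(\cE_N(u/|u|)>t\big)\le Ct^{-1/20}$.
\end{enumerate}
\end{proposition}

The second says that regular distributions attain the free energy within a number of correlation times that does not depend on $\beta$.

\begin{proposition}[Finite-time free energy]\label{finite}
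There is a universal $T_0$ such that for all integers $T\ge T_0$ and all probability measures $\mu$,
\[
\psi_{TN}(\mu)\ge TN\ff-C\sqrt T\log T-\log\big(1+\cD(\mu)\big).
\]
\end{proposition}

\subsection{Organization of the article}\

\noindent$\bullet$ Section~\ref{secmom} contains the moment bounds for a single block and the first consequences of Proposition~\ref{reg}.

\noindent$\bullet$ Sections~\ref{secloc} and~\ref{secmass} deduce Theorems~\ref{main1} and~\ref{main2} from the two propositions.

\noindent$\bullet$ Section~\ref{secreg} proves Proposition~\ref{reg}, using only Lemma~\ref{second} and \eqref{convex}.

\noindent$\bullet$ Section~\ref{secfinite} proves Proposition~\ref{finite}.

\section{Block moments}\label{secmom}

\subsection{Second moments}
Renewal computations of the following kind are standard in the critical window; compare \cite{CSZ,BN}.

\begin{lemma}\label{second}
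Let $\nu$ be a probability measure and let $1\le m\le N$. Put $u:=\nu Z_{0,m}$ and $V:=\cE_m(\nu)/L_m$. For every measure $g$ and every $k\le m$,
\begin{align}
\Var|u|&\le V,\label{var}\\
\E\|u*g\|_2^2&\le\frac{1+V}m\Big(|g|^2+\sum_{j=0}^{m-1}\|g*q_j\|_2^2\Big),\label{conv}\\
\E\,\cE_k(u)&\le C(1+V)\sqrt{k/m}.\label{energy}
\end{align}
Moreover, for every integer $T\ge1$,
\begin{equation}\label{long}
\Var|\nu Z_{0,TN}|\le2Te^T\cE_N(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Write $u_b:=\nu Z_{0,b}$ and $v_b:=\sigma^2\E\|u_{b-1}*q_1\|_2^2$. Iterating $u_b=(u_{b-1}*q_1)(1+\eta(b,\cdot))$ gives, for every $n$,
\[
u_n=\nu*q_n+\sum_{b=1}^n\big[(u_{b-1}*q_1)\,\eta(b,\cdot)\big]*q_{n-b}.
\]
The terms indexed by different space-time sites are orthogonal. Therefore $\Var|u_n|=\sum_{b\le n}v_b$ and
\begin{equation}\label{orth}
\E\|u_n*g\|_2^2=\|\nu*q_n*g\|_2^2+\sum_{b=1}^nv_b\|g*q_{n-b}\|_2^2 .
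\end{equation}
Taking $g=q_1$ yields the renewal equation
\begin{equation}\label{renewal}
\sigma^{-2}v_b=\|\nu*q_b\|_2^2+\sum_{a<b}v_ar_{b-a}.
\end{equation}
Summing over $b\le m$ gives $L_m\sum_{b\le m}v_b\le\cE_m(\nu)$, which is \eqref{var}.

Next, multiply \eqref{renewal} by $b$, write $b=a+(b-a)$ inside the sum, and use $jr_j\le1/\pi$. With $A:=\max_{b\le m}bv_b$ we obtain $\sigma^{-2}A\le1/\pi+R_mA+V/\pi$. Hence $A\le(1+V)/\pi$. Now consider \eqref{orth} with $n=m$. The first term is at most $|g|^2/(\pi m)$. The terms with $b\le m/2$ add up to at most $2V|g|^2/(\pi m)$. For $b>m/2$ we have $v_b\le2(1+V)/(\pi m)$. This proves \eqref{conv}.

For $g=q_a$ with $a\le m$, the bracket in \eqref{conv} is at most $C(1+\log(m/a))\le C\sqrt{m/a}$. Summing over $a\le k$ proves \eqref{energy}.

Finally, $\sum_{a\ge1}r_ae^{-a/N}\le R_N+1/2\le\sigma^{-2}-1/2$. Multiplying \eqref{renewal} by $e^{-b/N}$ and summing gives
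\[
\sum_{b\le TN}e^{-b/N}v_b\le2\cE_{TN}(\nu)\le2T\cE_N(\nu),
\]
and \eqref{long} follows.
\end{proof}

\subsection{Regularity at all times}

\begin{lemma}\label{alltimes}
For every probability measure $\nu$ and every integer $T\ge1$,
\begin{equation}\label{crude}
\psi_{TN}(\nu)\ge-\tfrac12\log\big(1+\cE_N(\nu)\big)-CT .
\end{equation}
For every $k\ge2N$ and $\delta\in(0,1]$,
\begin{equation}\label{typical}
\E\log\big(1+\cD(\mu_k)\big)\le C,\qquad \P\big(\cE_{\lfloor\delta N\rfloor}(\mu_k)>\delta^{1/4}\big)\le C\delta^c .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{convex} and \eqref{var}, $\psi_N(\nu)\ge-\frac12\log(1+\cE_N(\nu))$. Apply this conditionally to each of the $T$ consecutive intervals of length $N$. For all but the first, Proposition~\ref{reg}(b) bounds the expectation of the right side from below by $-C$. This gives \eqref{crude}.

Now write $\mu_k=u/G$, where $u=\mu_{k-N}Z_{k-N,k}$ and $G=|u|$. Given the environment up to time $k-N$, the expectation of $G^{-1}$ is at most $1+\cE_N(\mu_{k-N})$, by \eqref{convex} and \eqref{var}. Since $k-N\ge N$, Proposition~\ref{reg}(b) gives, for $t\ge1$,
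\[
\P(G<1/t)\le\P\big(\cE_N(\mu_{k-N})>\sqrt t\big)+2t^{-1/2}\le Ct^{-1/40}.
\]
Proposition~\ref{reg}(a) and Markov's inequality then yield
\[
\P(\cD(\mu_k)>t)\le\P(G<t^{-1/2})+\P(\cD(u)>t^{1/2})\le Ct^{-1/80},
\]
which implies the first bound in \eqref{typical}. In the same way, the probability in the second bound is at most
\[
\P(G<\delta^{1/16})+\P\big(\cE_{\lfloor\delta N\rfloor}(u)^{1/2}>\delta^{3/16}\big)\le C\delta^c.\qedhere
\]
\end{proof}

\section{The localization length}\label{secloc}

\begin{proof}[Proof of Theorem \ref{main1}]\

\step{Step 1. Small balls.}
Let $j:=\lfloor r^2N\rfloor\ge1$, so that $r\sqrt N\le2\sqrt j$. For $a\le j$ we have $P(|S_a|\le2\sqrt j)\ge3/4$. Hence, for every measure $\mu$ and every $x$, the measure $\mu*q_a$ gives mass at least $\frac34\mu(\BB(x,r\sqrt N))$ to $\BB(x,4\sqrt j)$. This ball has at most $Cj$ points. Applying Cauchy--Schwarz and summing over $a\le j$, we get
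\[
\max_x\mu\big(\BB(x,r\sqrt N)\big)\le C\cE_j(\mu)^{1/2}.
\]
Part (ii) now follows from \eqref{typical} with $\delta=r^2$.

\medskip
For part (i), note that the box containing $x$ is a subset of $\BB(x,\sqrt N)$. It is therefore enough to prove
\begin{equation}\label{dust}
\frac1n\sum_{k=1}^n\E\,\Delta_\delta(\mu_k)\le\frac{C}{(\log\delta^{-1})^{1/3}}+\frac{CN}n\log\frac1{\beta\delta}.
\end{equation}
Since $\Delta_\delta$ is nondecreasing in $\delta$ and at most $1$, we may assume that $n\ge2N$ and that $\delta=e^{-8T}$ for an integer $T\ge T_0$. Put $M:=TN$.

\step{Step 2. Diffuse mass does not decay.}
Consider the event
\[
A_k:=\big\{\Delta_\delta(\mu_k)\ge1/T\big\}\cap\big\{\cE_{\lfloor\delta N\rfloor}(\mu_k)\le\delta^{1/4}\big\}.
\]
Let $\rho$ be the restriction of $\mu_k$ to the boxes of mass less than $\delta$. For $a\le N$, \eqref{rw} gives
\[
\|\rho*q_a\|_2^2\le\|\rho*q_a\|_\infty\le\delta\sup_y\sum_i\max_{x\in B_i}q_a(y-x)\le C\delta/a .
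\]
We use this for $a>\delta N$, and $\rho\le\mu_k$ for the remaining $a$. On $A_k$ this gives
\[
\cE_N(\rho)\le\delta^{1/4}+C\delta(1+\log\delta^{-1})\le Ce^{-2T}.
\]
The probability measure $\hat\rho:=\rho/|\rho|$ therefore has $\cE_N(\hat\rho)\le CT^2e^{-2T}$. By \eqref{long} and \eqref{convex}, $\psi_M(\hat\rho)\ge-C$. Consequently, on $A_k$,
\[
\psi_M(\mu_k)\ge\log|\rho|+\psi_M(\hat\rho)\ge-\log T-C .
\]
By Theorem~\ref{inputF}, $-M\ff\ge cT$. Using Proposition~\ref{finite} on the complement of $A_k$, we find
\begin{equation}\label{drift}
\psi_M(\mu_k)-M\ff\ge cT\one_{A_k}-C\sqrt T\log T-\log\big(1+\cD(\mu_k)\big).
\end{equation}

\step{Step 3. Averaging over time.}
Let $F_j:=\E\log Z_j$. Then $\E\psi_M(\mu_k)=F_{k+M}-F_k$, and so
\[
\sum_{k=2N}^n\E\psi_M(\mu_k)=\sum_{j=n+1}^{n+M}F_j-\sum_{j=2N}^{2N+M-1}F_j .
\]
In the first sum on the right, $F_j\le j\ff\le n\ff$. The sequence $F_j$ is nonincreasing by Jensen's inequality. In the second sum we thus have, by \eqref{crude},
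\[
F_j\ge F_{(T+2)N}\ge-\tfrac12\log(1+R_N)-CT\ge-C(\lambda+T).
\]
Since $\ff\le0$, it follows that
\[
\sum_{k=2N}^n\big(\E\psi_M(\mu_k)-M\ff\big)\le CM(\lambda+T).
\]
Combining this with \eqref{drift} and \eqref{typical} gives
\[
\frac1n\sum_{k=2N}^n\P(A_k)\le\frac{C\log T}{\sqrt T}+\frac{CN}n(\lambda+T).
\]
For $k\ge2N$, \eqref{typical} also gives $\E\Delta_\delta(\mu_k)\le1/T+\P(A_k)+C\delta^c$. The times $k<2N$ contribute at most $2N/n$ to the average. This proves \eqref{dust}.
\end{proof}

\section{Level sets and mass concentration}\label{secmass}

\begin{proof}[Proof of Theorem \ref{main2}]
For $a>0$ put $Y(a):=(\log(Na)-\lambda)/\sqrt{2\lambda}$. Let $F$ be a bounded function with bounded continuous derivative, and let $\bar F:=\int F\,d\Phi$. The function $h(a):=aF(Y(a))$, with $h(0):=0$, is Lipschitz with constant $K:=\|F\|_\infty+\|F'\|_\infty$. For part (i) it suffices to show that
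\begin{equation}\label{target}
\frac1n\sum_{k=1}^n\E\Big|\sum_xh(\mu_k(x))-\bar F\Big|\longrightarrow0 .
\end{equation}

\step{Step 1. Setup.}
Fix $\delta\in(0,1/2)$ and put $m':=2\lceil\delta N/8\rceil$ and $m:=2m'$. For small $\beta$ we have $\delta N/2\le m\le\delta N$. For $k\ge3N$, we condition on the environment up to time $k-m$ and write
\[
\nu:=\mu_{k-m},\qquad u:=\nu Z_{k-m,k},\qquad G:=|u|,\qquad w:=\nu*q_m .
\]
In Steps 1--4 all expectations are conditional, and we assume that
\begin{equation}\label{goodnu}
\cE_{\lfloor\delta N\rfloor}(\nu)\le\delta^{1/4}.
\end{equation}
Then $\Var G\le\delta^{1/4}$ by \eqref{var}. Where $w(x)>0$, let $W_x:=u(x)/w(x)$, which has mean one. We call $x$ \emph{good} if
\[
w(x)\ge\delta^3/N\qquad\text{and}\qquad\E W_x^2\le\delta^{-5}\beta^{-2}.
\]

\step{Step 2. Most points are good.}
At most $1/\delta$ boxes have $\nu$-mass at least $\delta$. The set $A$ of points within distance $\sqrt{N/\delta}$ of these boxes has at most $CN\delta^{-2}$ elements. By Chebyshev's inequality, $w(A^c)\le\Delta_\delta(\nu)+\delta$. Hence
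\[
w\big(\{x:w(x)<\delta^3/N\}\big)\le\Delta_\delta(\nu)+C\delta .
\]
Next, \eqref{conv} with $g=\one_{\{0\}}$ gives $\sum_x\E u(x)^2\le C\beta^{-2}/(\delta N)$. Therefore
\[
\sum_{x:\,w(x)\ge\delta^3/N}w(x)\,\E W_x^2\le C\delta^{-4}\beta^{-2}.
\]
By Markov's inequality, the points that are not good have $w$-mass at most $\Delta_\delta(\nu)+C\delta$.

\step{Step 3. The size-biased law at a good point.}
Let $x$ be good. By definition, $\varphi_{W_x}(2)\le\lambda+O_\delta(1)$. We now average over the environment in $(k-m,k-m']$ and use $\|\nu*q_{m'}\|_\infty\le C/m'$. Jensen's inequality and Theorem~\ref{inputKPZ} give
\[
\E\log W_x\le\log\frac{C}{m'w(x)}+\E\log\sum_yZ_{k-m',k}(y,x)\le-\lambda+O_\delta(1).
\]
Thus $\varphi_{W_x}(0)\ge\lambda-O_\delta(1)$. By Theorem~\ref{inputLX}, uniformly for $|s|<1$,
\[
\E W_x^{1+s}=\exp\big\{s(1+s)(\lambda+O_\delta(1))\big\}.
\]
Moreover $\log(Nw(x))=O_\delta(1)$, because $w\le C/m$. For fixed $\theta\in\R$ and $s=\theta/\sqrt{2\lambda}$ we obtain
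\[
\E\big[W_xe^{\theta Y(u(x))}\big]=(Nw(x))^se^{-s\lambda}\,\E W_x^{1+s}=\exp\big\{\theta^2/2+O_\delta(|s|)\big\}.
\]
So under the law weighted by $W_x$, the variable $Y(u(x))$ converges to a standard Gaussian as $\beta\to0$, uniformly in $\nu$ and in the good point $x$. Let $H:=\sum_xh(u(x))$. Since $\E H=\sum_xw(x)\E[W_xF(Y(u(x)))]$, Step 2 yields
\begin{equation}\label{mean}
|\E H-\bar F|\le CK\big(\Delta_\delta(\nu)+\delta\big)+o(1),
\end{equation}
where $o(1)$ is deterministic and tends to $0$ as $\beta\to0$ with $\delta$ fixed.

\step{Step 4. Concentration.}
We use an argument of Newman \cite{Newman}. Each $u(x)$ is increasing in $\omega$ and $h$ is $K$-Lipschitz, so both $KG+H$ and $KG-H$ are increasing in $\omega$. By Harris' inequality their covariance is nonnegative, that is,
\[
\Var H\le K^2\Var G\le K^2\delta^{1/4}.
\]
Since $\mu_k=u/G$, we also have $|\sum_xh(\mu_k(x))-H|\le K|G-1|$. Together with \eqref{mean} this gives
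\[
\E\Big|\sum_xh(\mu_k(x))-\bar F\Big|\le CK\big(\Delta_\delta(\nu)+\delta^{1/8}\big)+o(1).
\]

\step{Step 5. Conclusion.}
By \eqref{typical}, the assumption \eqref{goodnu} fails with probability at most $C\delta^c$. The quantity inside the expectation in \eqref{target} never exceeds $2K$. Averaging over $k$, and using \eqref{dust} and $n/(N\lambda)\to\infty$, we see that the upper limit in \eqref{target} is at most $CK(\log\delta^{-1})^{-1/3}$. Letting $\delta\to0$ proves part (i).

For part (ii), let $a_y:=e^{y\sqrt{2\lambda}}/(\beta N)$ and $A_y:=\{x:\mu_k(x)>a_y\}$. By part (i), $\mu_k(A_y)\to\Phi(-y)$ in probability. If $\Phi(-y)>t$, then with probability tending to one
\[
\cN_k(t)\le\#A_y\le1/a_y .
\]
Every set $A$ satisfies $\mu_k(A)\le\mu_k(A_y)+a_y\#A$. So if $\Phi(-y)<t$, then with probability tending to one
\[
\cN_k(t)\ge\frac{t-\Phi(-y)}{2a_y}.
\]
It remains to let $y$ approach $-\Phi^{-1}(t)$ from either side and to recall that $\log N=\pi/\beta^2+O(1)$.
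\end{proof}

\section{Regularization through independent blocks}\label{secreg}

\begin{proof}[Proof of Proposition \ref{reg}]\

\step{Step 1. A single block.}
Let $\nu$, $m$ and $V$ be as in Lemma~\ref{second}. Put $G:=|\nu Z_{0,m}|$ and $\nu':=\nu Z_{0,m}/G$. By homogeneity, \eqref{energy} and Cauchy--Schwarz,
\begin{equation}\label{biased}
\E\big[G\,\cE_k(\nu')^{1/2}\big]\le C(1+V)^{1/2}(k/m)^{1/4},\qquad k\le m .
\end{equation}
If $\cE_m(\nu')>t$, then either $\cE_m(\nu Z_{0,m})>t^{1/2}$ or $G^{-1}>t^{1/4}$. We have $\E G^{-1}\le1+V$ by \eqref{convex} and \eqref{var}. Hence, for all $t>0$,
\begin{equation}\label{unbiased}
\P\big(\cE_m(\nu')>t\big)\le C(1+V)\,t^{-1/4}.
\end{equation}

\step{Step 2. The scales.}
Let $J$ be the largest integer with $2^J\le L_1$. For $1\le j\le J$, let $m_j$ be the largest $m$ with $L_m\ge2^j$. By \eqref{rw},
\[
\frac1\pi\log\frac N{m_j}\ge R_N-R_{m_j}=L_{m_j}-L_N\ge2^j-\frac54\ge\frac{3j}4,
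\]
so $m_j\le10^{-j}N$. Put $m_0:=N-\sum_{j\ge1}m_j\ge8N/9$. Then $m_0\ge m_1\ge\dots\ge m_J\ge1$, and
\[
2^j\le L_{m_j}\le2^{j+1}\qquad(0\le j\le J).
\]

Cut $(0,N]$ into consecutive blocks of lengths $m_J,m_{J-1},\dots,m_0$, in this order. Let $\nu_j$ be the normalized endpoint measure at the beginning of the block of length $m_j$. Thus $\nu_J=\mu$, and we set $\nu_{-1}:=u/|u|$. Let $G_j$ be the factor by which this block multiplies the mass, so that $u=G_J\cdots G_0\,\nu_{-1}$. The environment in the block is independent of $\nu_j$ and of $G_J,\dots,G_{j+1}$, so Step 1 applies conditionally with
\[
V_j:=\cE_{m_j}(\nu_j)/L_{m_j}.
\]
Whatever $\mu$ is, $V_J\le R_{m_J}/L_{m_J}\le\sigma^{-2}2^{-J}\le3$. For $j\ge1$, \eqref{scale} gives
\begin{equation}\label{recursion}
V_{j-1}\le\frac{\cE_{m_j}(\nu_{j-1})+L_{m_j}-L_{m_{j-1}}}{L_{m_{j-1}}}\le3+2^{1-j}\cE_{m_j}(\nu_{j-1}).
\end{equation}

\step{Step 3. Contraction under size-biasing.}
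Let $y_j:=\E[G_J\cdots G_{j+1}(1+V_j)^{1/2}]$, so that $y_J\le2$. Each $G_j$ has conditional mean one. By \eqref{recursion} and \eqref{biased},
\[
y_{j-1}\le2+C2^{-j/2}y_j\qquad(1\le j\le J).
\]
Iterating, $y_0\le2\sum_{i\ge0}C^i2^{-i(i+1)/4}$, which is a finite universal constant. Applying \eqref{biased} to the last block gives $\E\,\cE_k(u)^{1/2}\le C(k/N)^{1/4}$ for $k\le m_0$. For $m_0<k\le N$ the same bound holds because $\cE_k\le2\cE_{m_0}$.

\step{Step 4. The local norm.}
Since $\cD$ is homogeneous and subadditive, it suffices to treat a point mass $\mu$, which we may place in $B_0$. For a box $B_i$ let $d:=1+|i|$ and $k:=\lfloor Nd^{-12}\rfloor$. Then $R_N-R_k\le C(1+\log d)$. This also holds when $k=0$, since then $N<d^{12}$. By \eqref{scale},
\[
\cE_N(u\one_{B_i})^{1/2}\le\cE_k(u)^{1/2}+C\,u(B_i)\sqrt{1+\log d}.
\]
By Step 3 and \eqref{rw}, the expectation of the right side is at most $Cd^{-3}$. This is summable over $i\in\Z^2$, which completes the proof of (a).

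\step{Step 5. The original law.}
By \eqref{recursion}, the event $\{V_{j-1}>4\}$ requires $\cE_{m_j}(\nu_{j-1})>2^{j-1}$. So \eqref{unbiased} gives $\P(V_j\le4<V_{j-1})\le C2^{-j/4}$. As $V_J\le3$, we obtain
\[
\P(V_i>4)\le C2^{-i/4}\one_{\{i<J\}}\qquad(0\le i\le J).
\]
Given $t\ge1$, choose $i:=\min\{J,\lfloor\frac15\log_2t\rfloor\}$. Then $\P(V_i>4)\le Ct^{-1/20}$.

We treat all the remaining time as one block, of length $m=m_i+\dots+m_0\in[N/2,N]$. On $\{V_i\le4\}$, \eqref{scale} gives
\[
\cE_m(\nu_i)/L_m\le\cE_{m_i}(\nu_i)+L_{m_i}\le5L_{m_i}\le10\,t^{1/5}.
\]
By \eqref{unbiased}, the conditional probability that $\cE_m(\nu_{-1})>t/2$ is then at most $Ct^{1/5-1/4}$. Since $\cE_N\le2\cE_m$, this proves (b).
\end{proof}

\section{The free energy in finite time}\label{secfinite}

\begin{proof}[Proof of Proposition \ref{finite}]
Let $T$ be large and set
\[
M:=TN,\qquad p:=T^{-1/2},\qquad \Psi:=\psi_{M-N}(q_N),\qquad \Gamma:=e^{p(1-p)\Psi}.
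\]
The quantity $\Psi$ is the expected log-partition function at time $M$ when the disorder in $(0,N]$ is removed. We compare both $M\ff$ and $\psi_M(\mu)$ with it. Since $\cE_N(q_N)=R_{2N}-R_N\le1$, \eqref{crude} gives $-CT\le\Psi\le0$. In particular,
\begin{equation}\label{gamma}
\Gamma\ge e^{-CpT},\qquad \frac1p\log\big(CT^8\Gamma\big)\le\Psi+C\sqrt T\log T .
\end{equation}

\step{Step 1. Box-to-box fractional moments.}
Define
\[
X_{i,i'}:=\frac1N\sum_{x\in B_i,\ y\in B_{i'}}Z_{N,M}(x,y).
\]
Its law depends only on $i'-i$. By \eqref{llt}, $X_{i,i'}$ is at most $C$ times the sum of two variables distributed as $|q_NZ_{N,M}|$. Hence \eqref{convex} gives $\E X_{i,i'}^p\le C\Gamma$.

By Jensen's inequality and \eqref{rw}, we also have $\E X_{i,i'}^p\le Ce^{-cp|i'-i|^2/T}$. The sum of this bound over $|i'-i|>T^2$ is at most $C(T/p)e^{-cpT^3}$. By \eqref{gamma} this is less than $\Gamma$ for $T\ge T_0$. Therefore
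\begin{equation}\label{boxes}
\sum_{i'}\E X_{0,i'}^p=\sum_i\E X_{i,0}^p\le CT^4\Gamma .
\end{equation}

\step{Step 2. Upper bound on the free energy.}
Let $\Sigma(u):=\sum_iu(B_i)^p$, and let $\nu$ be a probability measure on $B_0$. By \eqref{rw},
\[
\nu*q_N\le\frac1N\sum_i\alpha_i\one_{B_i},\qquad \alpha_i:=Ce^{-c|i|^2},\qquad \sum_i\alpha_i^p\le C/p .
\]
We average over the environment in $(0,N]$ by Jensen's inequality, and use the subadditivity of $x\mapsto x^p$. This gives
\[
\E\,\Sigma(\nu Z_{0,M})\le\sum_{i,i'}\alpha_i^p\,\E X_{i,i'}^p\le CT^5\Gamma .
\]
Splitting an arbitrary measure $u$ into boxes, we get $\E\,\Sigma(uZ_{0,M})\le CT^5\Gamma\,\Sigma(u)$. By iteration, $\E Z_{jM}^p\le(CT^5\Gamma)^j$ for all $j$. Jensen's inequality and \eqref{gamma} now yield
\begin{equation}\label{upper}
M\ff\le\Psi+C\sqrt T\log T .
\end{equation}

\step{Step 3. Restoring the disorder in the first correlation time.}
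Let $\nu$ again be a probability measure on $B_0$. In Steps 3--5 we show that
\begin{equation}\label{lower}
\psi_M(\nu)\ge\Psi-C\sqrt T\log T-\tfrac12\log\big(1+\cE_N(\nu)\big).
\end{equation}
Let $D:=\bigcup_{|i|\le T^2}B_i$ and $g(x):=\sum_{y\in D}Z_{N,M}(x,y)$. This is a random measure, independent of $u:=\nu Z_{0,N}$. By translation invariance, $\psi_M(\nu)\ge\E\log\langle\tau_zu,g\rangle$ for every $z\in B_0$. We apply the first inequality in \eqref{convex} conditionally on $g$ and obtain
\begin{equation}\label{split}
\psi_M(\nu)\ge2\,\E\log\langle\tau_z\nu*q_N,g\rangle-\tfrac12\,\E\log\E\big[\langle\tau_zu,g\rangle^2\,\big|\,g\big].
\end{equation}

\step{Step 4. The first term in \eqref{split}.}
For $x\in B_0+B_0$, write $|(\tau_xq_N)Z_{N,M}|=U+U'$, where $U:=\langle\tau_xq_N,g\rangle$ and $U'$ is the mass ending outside $D$. Then $\E\log(U+U')=\Psi$. By \eqref{rw}, $\E U'\le Ce^{-cT^3}$, and so $\E U\ge1/2$. By \eqref{convex} and \eqref{long},
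\[
\E U^{-1}\le\frac{\E U^2}{(\E U)^3}\le8\,(1+2Te^T).
\]
Using $\log(1+t)\le\sqrt t$ and Cauchy--Schwarz, we get
\[
\Psi-\E\log U=\E\log(1+U'/U)\le\big(\E U'\cdot\E U^{-1}\big)^{1/2}\le C .
\]
The measure $\tau_z\nu*q_N$ is a convex combination of the measures $\tau_xq_N$. By concavity of the logarithm, the first term in \eqref{split} is at least $2\Psi-C$.

\step{Step 5. The second term in \eqref{split}.}
Write $g=h*q_1$, where
\[
h(x):=\big(1+\eta(N+1,x)\big)\sum_{y\in D}Z_{N+1,M}(x,y).
\]
Let $\check g(x):=g(-x)$. Then $\sum_{z\in\Z^2}\langle\tau_zu,g\rangle^2=\|u*\check g\|_2^2$. Since $\#B_0\ge N/4$ and $|h|=|g|$, \eqref{conv} gives
\begin{equation}\label{avg}
\frac1{\#B_0}\sum_{z\in B_0}\E\big[\langle\tau_zu,g\rangle^2\,\big|\,g\big]
\le4\big(1+\cE_N(\nu)\big)\Big(\frac{|g|}N\Big)^2\Big(1+\cE_N\big(h/|h|\big)\Big).
\end{equation}

Reading paths backwards shows that $h$ is an unnormalized endpoint measure. It is obtained from the initial measure $(1+\eta(M,\cdot))\one_D$ by running the polymer for $M-N-1\ge N$ steps in the environment $\omega(M-j,\cdot)$, $j\ge1$. Applying Proposition~\ref{reg}(b) conditionally to the last $N$ of these steps, we get
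\[
\E\log\big(1+\cE_N(h/|h|)\big)\le C .
\]
Next, $|g|/N=\sum_i\sum_{|i'|\le T^2}X_{i,i'}$. By \eqref{boxes} and \eqref{gamma},
\[
\E\log\frac{|g|}N\le\frac1p\log\E\Big(\frac{|g|}N\Big)^p\le\frac1p\log\big(CT^8\Gamma\big)\le\Psi+C\sqrt T\log T .
\]
We now average \eqref{split} over $z\in B_0$ and use the concavity of the logarithm together with \eqref{avg}. The averaged second term is at least
\[
-\Psi-C\sqrt T\log T-\tfrac12\log\big(1+\cE_N(\nu)\big).
\]
Adding the bound from Step 4 proves \eqref{lower}.

\step{Step 6. Conclusion.}
Write a general probability measure as $\mu=\sum_i\mu(B_i)\nu_i$, where $\nu_i$ is a probability measure on $B_i$. Then $\sum_i\mu(B_i)\cE_N(\nu_i)^{1/2}=\cD(\mu)$. By concavity and translation invariance of $\psi_M$, and by \eqref{lower},
\begin{align*}
\psi_M(\mu)&\ge\Psi-C\sqrt T\log T-\sum_i\mu(B_i)\log\big(1+\cE_N(\nu_i)^{1/2}\big)\\
&\ge\Psi-C\sqrt T\log T-\log\big(1+\cD(\mu)\big).
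\end{align*}
The proposition follows from \eqref{upper}.
\end{proof}

\end{document}
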